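\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definitions}

\newcommand{\F}{\mathbb F}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sB}{\mathscr B}
\newcommand{\sE}{\mathscr E}
\newcommand{\sG}{\mathscr G}
\newcommand{\sL}{\mathscr L}
\newcommand{\sN}{\mathscr N}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\pr}{pr}

\title[Moments in every short interval]{Moments of $L$-functions over function fields in every short interval}
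\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The recipe of Conrey, Farmer, Keating, Rubinstein, and Snaith predicts all even moments of the Riemann zeta-function. One expects the prediction to hold on every interval $[T,T+T^\theta]$ with $\theta>0$, although even a square-root error term would give only $\theta>1/2$. We prove the function field analogue of this statement for every moment and every $\theta>0$, with all lower order terms and a power saving. The constant field is fixed, and is large in terms of the moment and $\theta$. We first show that the moments are almost independent of the interval. We then evaluate them by showing that they almost satisfy the same linear recurrence as the moments of characteristic polynomials of unitary matrices.
\end{abstract}

\maketitle

\section{Introduction and results}

This paper concerns the short interval moments
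\begin{equation}\label{eqn: zeta}
\frac1{T^\theta}\int_T^{T+T^\theta}|\zeta(\tfrac12+it)|^{2k}\,dt .
\end{equation}
We evaluate their function field analogues for every positive integer $k$ and every $\theta>0$, with no exceptional intervals, over any fixed finite field of large enough characteristic.

Keating and Snaith~\cite{ks} used random matrices to predict the leading term of \eqref{eqn: zeta} for $\theta=1$, and the \emph{recipe} of \cite{cfkrs} predicts all the lower order terms. An asymptotic formula for \eqref{eqn: zeta} is known for $k=1$ when $\theta$ exceeds a number slightly below $1/3$, and for $k=2$ when $\theta>2/3$ (see \cite{ivic}). The error term conjectured in \cite{cfkrs} for the integral over $[0,T]$ is $O(T^{1/2+\varepsilon})$, and this says nothing about \eqref{eqn: zeta} when $\theta\le1/2$. For Dirichlet $L$-functions, a short interval corresponds to a coset in the group of characters. Petrow and Young~\cite{py} bounded the fourth moment along a coset in their proof of the Weyl bound, and Garcia and Young~\cite{gy} evaluated the second moment along certain cosets.

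Conrey and Keating~\cite{ck5} proposed a heuristic that builds the recipe out of lower twisted moments, and Baluyot and Conrey~\cite{bc} proved its analogue for the unitary group. Function fields lie between these two settings, since their $L$-functions are both Euler products and characteristic polynomials of unitary matrices. For the family that plays the role of $\zeta(s)$, Katz~\cite{katzwitt} proved equidistribution as the size $q$ of the constant field tends to infinity. For fixed $q$, Andrade and Yiasemides~\cite{ay} treated the fourth moment. Sawin~\cite{sawinrep,sawinshort} evaluated moments with at most one conjugate factor, and deduced the general case of the recipe from a hypothesis on the vanishing of cohomology. For quadratic characters and large fixed $q$, the recipe is a theorem~\cite{bdpw,mpprw}. All these function field results average over a complete family.

We now define the moments that we study.

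\begin{definition}
Let $\F_q$ have characteristic $p$, and put $u=1/x$. Let $\cX_n$ be the group of the $q^n$ characters of $1+u\F_q[[u]]$ that are trivial on $1+u^{n+1}\F_q[[u]]$, and let $\mathcal F_N=\cX_{N+1}\smallsetminus\cX_N$. For monic $f\in\F_q[x]$ we write $\chi(f)$ for $\chi(u^{\deg f}f)$, and we set
\[
L(z,\chi):=\sum_{f\text{ monic}}\chi(f)\,(z/\sqrt q)^{\deg f}.
\]
An \emph{interval} is a coset $\chi_0\cX_h$ with $\chi_0\in\mathcal F_N$ and $0\le h\le N$. For $\mathcal S\subseteq\mathcal F_N$ and multisets $A=\{\alpha_1,\dots,\alpha_k\}$ and $B=\{\beta_1,\dots,\beta_k\}$, the \emph{moment} over $\mathcal S$ is
\[
\cM(\mathcal S;A,B):=\frac1{|\mathcal S|}\sum_{\chi\in\mathcal S}\int_0^1\prod_{j=1}^kL(\alpha_je^{2\pi it},\chi)\,L(\beta_je^{-2\pi it},\overline\chi)\,dt .
\]
We put $\cM_N(A,B):=\cM(\mathcal F_N;A,B)$, and we often omit $A$ and $B$.
\end{definition}

The functions $f\mapsto\chi(f)e^{2\pi it\deg f}$ are the unitary Hecke characters of $\F_q(x)$ that are ramified only at infinity, so they correspond to the functions $n\mapsto n^{it}$. The height $T$ corresponds to $q^N$, and the length $T^\theta$ to $q^h$. By Weil's theorem, if $\chi\in\mathcal F_N$ then $L(z,\chi)=\det(I-z\Theta_\chi)$ for some $\Theta_\chi\in U(N)$.

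To state the prediction of the recipe, call a pair $w=(U,V)$ of subsets of $\{1,\dots,k\}$ with $|U|=|V|$ a \emph{swap}. There are $D:=\binom{2k}k$ swaps. Put $\gamma^w=\prod_{j\in U}\alpha_j\prod_{j\in V}\beta_j$ and
\[
A_w=\{\alpha_j:j\notin U\}\cup\{\beta_j^{-1}:j\in V\},\qquad
B_w=\{\beta_j:j\notin V\}\cup\{\alpha_j^{-1}:j\in U\}.
\]
With $Z(A,B)=\prod_{i,j}(1-\alpha_i\beta_j)^{-1}$, the formula of \cite{cfkrs2} that is reproved in \cite{bc} reads
\begin{equation}\label{eqn: cue}
\int_{U(N)}\prod_{j=1}^k\det(I-\alpha_jg)\det(I-\beta_jg^*)\,dg=\sum_w(\gamma^w)^NZ(A_w,B_w).
\end{equation}
Let $\tau_A(f)$ be the sum of $\prod_j\alpha_j^{\deg f_j}$ over all factorizations $f=f_1\cdots f_k$ into monic polynomials, and write
\[
\mathcal Z(A,B):=\sum_{f\text{ monic}}\frac{\tau_A(f)\tau_B(f)}{q^{\deg f}}=\mathcal A(A,B)Z(A,B).
\]
The factor $\mathcal A$ is an Euler product that converges absolutely when all $|\alpha_j|,|\beta_j|<q^{1/4}$, and this continues $\mathcal Z$ meromorphically. The recipe predicts the main term
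\[
\mathcal R_N(A,B):=\sum_w(\gamma^w)^N\mathcal Z(A_w,B_w).
\]
As in \eqref{eqn: cue}, the poles of the individual terms cancel, and the sum is understood by analytic continuation.

\begin{theorem}\label{thm: main}
Let $k$ be a positive integer and $0<\theta\le1$. There is a number $q_0(k,\theta)$ with the following property. Suppose that $q\ge q_0(k,\theta)$ and
\begin{equation}\label{eqn: hyp}
p>\max\{2k,\,1+1/\theta\},\qquad \theta N\le h\le N .
\end{equation}
Then for every $\chi_0\in\mathcal F_N$ and all $\alpha_j,\beta_j$ of modulus $1$,
\begin{equation}\label{eqn: main}
\cM(\chi_0\cX_h;A,B)=\mathcal R_N(A,B)+O\big(q^{-h/(50k)}\big).
\end{equation}
The implied constant depends only on $k$, $\theta$, and $q$.
\end{theorem}

\begin{corollary}\label{cor: ks}
Under the same hypotheses,
\[
\frac1{q^h}\sum_{\chi\in\chi_0\cX_h}\int_0^1|L(e^{2\pi it},\chi)|^{2k}\,dt=P_k(N)+O\big(q^{-h/(50k)}\big),
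\]
where $P_k$ is a polynomial of degree $k^2$ that depends only on $k$ and $q$. Its leading coefficient is $a_k\prod_{j=0}^{k-1}j!/(j+k)!$, where $a_k$ is the value of $\mathcal A$ when all $\alpha_j=\beta_j=1$.
\end{corollary}

The point of Theorem~\ref{thm: main} is that $\theta$ may be arbitrarily small and that $\chi_0$ is arbitrary. By orthogonality, $\cM(\chi_0\cX_h)$ is a sum of about $q^{N-h}$ twisted moments of the complete family. Square-root cancellation in each of them would therefore not suffice when $\theta\le1/2$. On the other hand, our method needs $q$ to grow with $k$ and $1/\theta$, and it gives no information about $\zeta(s)$ itself.

\medskip
\noindent\textit{Note}: The range of $h$ is best possible apart from a factor of order $\log N$. This is shown by the classical characters attached to Hermitian curves. Take $N=q^a$ and $\chi_0(f)=\psi(\sum\rho^{N+1})$, where $\psi$ is a nontrivial additive character and $\rho$ runs over the zeros of $f$. The quadratic form $\operatorname{Tr}\rho^{N+1}$ on $\F_{q^{4a}}$ has a radical of size $q^{2a}$, so $|\operatorname{tr}\Theta_{\chi_0}^{4a}|=N$. Thus $\log|L(z,\chi_0)|$ has mean zero on the unit circle and a Fourier coefficient of size $N/(8a)$. Its maximum is then at least $N/(8a)$, and this single character makes \eqref{eqn: main} false for large $N$ if $h\le N/(5\log N)$.
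\medskip

We deduce Theorem~\ref{thm: main} from two estimates that are uniform in $q$. For a polynomial in the $\alpha_j$ and $\beta_j$, let $\|\cdot\|$ denote the sum of the absolute values of its coefficients. The first estimate compares a short interval with the long interval that contains it.

\begin{theorem}[Independence of the interval]\label{thm: independence}
Suppose that $N\ge1$ and that \eqref{eqn: hyp} holds. There is a constant $C=C(k,\theta)$ such that, for every $\chi_0\in\mathcal F_N$,
\[
\|\cM(\chi_0\cX_h)-\cM(\chi_0\cX_N)\|\le C^Nq^{2-h/(12k)} .
\]
\end{theorem}

To prove this, we write each coefficient of the moment as an exponential sum in $2k$ polynomials $f_j,g_j$ and one further polynomial $\omega$, which runs over the interval. The large Frobenius eigenvalues come from the critical points of the leading homogeneous part of the phase, and this part does not depend on the center of the interval. At a critical point, all the $f_j$ and $g_j$ divide $\omega$. We show that, outside a set of large codimension, the critical points are diagonal and the center can be removed by a local change of variables.

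We also need the moments over long intervals. The formula for them in \cite{sawinrep} is conditional, so we include a proof. Let
\[
\Delta(t):=\prod_w(1-\gamma^wt)=\sum_{i=0}^D\Delta_it^i .
\]
By \eqref{eqn: cue}, the random matrix moments satisfy a linear recurrence in $N$ with coefficients $\Delta_i$. The second estimate says that the arithmetic moments almost satisfy it too. We put $\cM_N=0$ for $N<0$.

\begin{theorem}[The recurrence]\label{thm: recurrence}
Suppose that $p>2k$. There is a constant $C=C(k)$ such that, for all $N\ge0$ and $\chi_0\in\mathcal F_N$, both
\[
\Big\|\sum_{i=0}^D\Delta_i\,\cM_{N-i}\Big\|\qquad\text{and}\qquad\|\cM(\chi_0\cX_N)-\cM_N\|
\]
are at most $C^{N+1}q^{C-N/(48k)}$.
\end{theorem}

The proof gives the swaps a concrete meaning. At a diagonal critical point, a simple zero of $\omega$ is a zero of equally many $f_j$ and $g_j$, so it is labelled by a swap. Sending such zeros to infinity lowers $N$ and produces the recurrence.

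The use of singular loci to control cohomology goes back to Hooley and Katz~\cite{hooley}. Hast and Matei~\cite{hm} and Sawin~\cite{sawinshort} applied it to short intervals, and our use of logarithmic derivatives follows \cite{sawinshort}. In our problem the critical locus is too large to discard, since it carries the main term. The complex in the proof of Theorem~\ref{thm: recurrence} is modelled on the Koszul complexes of homological stability~\cite{evw,mpprw}, although we use no stability theorem.

The paper is organized as follows. Section~\ref{sec: lemmas} introduces the exponential sums and states five lemmas about them. Theorems~\ref{thm: independence} and~\ref{thm: recurrence} are proved in Sections~\ref{sec: independence} and~\ref{sec: recurrence}. The three lemmas on critical points are proved in Section~\ref{sec: critical}. In Section~\ref{sec: recipe} we deduce Theorem~\ref{thm: main} and Corollary~\ref{cor: ks}. The other two lemmas are versions of known facts, and we prove them in Appendix~\ref{sec: appendix}.

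\section{Lemmas on exponential sums and their critical points}\label{sec: lemmas}

We fix an isomorphism $\Ql\cong\mathbb C$, where $\ell\ne p$. All functors are derived, and cohomology is taken over $\overline\F_q$. A Frobenius eigenvalue of modulus $q^{a/2}$ has \emph{weight} $a$. We write $\sL_\psi$ and $\sL_\eta$ for the sheaves attached to a nontrivial additive character $\psi$ and a multiplicative character $\eta$ of $\F_q$. By \cite{weil2}, the group $H^a_c$ of a product of pullbacks of these sheaves has weights at most $a$.

A complex $\sG$ is \emph{semiperverse} if $\dim\operatorname{supp}\mathcal H^a\sG\le-a$ for all $a$. This property is preserved by restriction, extension by zero, and finite pullback. By Artin's theorem, it is also preserved by direct image under affine maps~\cite[4.1.1]{bbd}. If $\sG$ is semiperverse on $Y$, then
\begin{equation}\label{eqn: semiperverse}
H^a_c(Y,\sG)=0\qquad\text{for }a>\dim Y .
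\end{equation}
We abbreviate ``universally locally acyclic'' to ULA. If $\sG$ is ULA for $\pi\colon Y\to S$, and $\sN$ is a complex on an open subset of $S$ with inclusion $\jmath$, then
\begin{equation}\label{eqn: ula}
\jmath_*(\sG\otimes\pi^*\sN)\cong\sG\otimes\pi^*\jmath_*\sN ,
\end{equation}
where $\jmath$ also denotes its base change to $Y$ \cite[Th.\ finitude, Appendice, 2.10]{sga}.

\subsection*{Boundary complexes}
Let $Y$ be smooth, let $z$ be the coordinate on $\Aff^1$, and let $\jmath\colon Y\times\Gm\to Y\times\Aff^1$ be the inclusion. For $n\ge1$ and a function $W$ on $Y\times\Aff^1$, which may be independent of $z$, put
\[
\sE_n(W):=\sL_\psi(W/z^n)\otimes\sL_\eta(z),\qquad \sB_n(W):=(\jmath_*\sE_n(W))|_{z=0}.
\]
We omit $n$ when it is $1$. The formation of $\sB_n$ commutes with smooth pullback.

Let $S$ be smooth. We say that a function $W$ on $Y\times S$ is \emph{trivial over $S$} at a geometric point if, on an \'etale neighborhood of the point, $W=W_0\circ\kappa$ for some function $W_0$ on a smooth variety $Y_0$ and some map $\kappa$ to $Y_0$ such that $(\kappa,\pr_S)$ is smooth. This holds with $\kappa=W$ wherever the differential of $W$ along $Y$ is nonzero.

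\begin{lemma}\label{lem: boundary}
\begin{enumerate}[(a)]
\item The complex $\sB_n(W)[\dim Y+1]$ is semiperverse, and is supported on the critical points of $W|_{z=0}$.
\item Suppose that $Y$ is an affine space, and that $\Gm$ scales the coordinates of $Y\times\Aff^1$ with positive weights and fixes $W/z^n$. Then
\[
R\Gamma_c(Y\times\Gm,\sE_n(W))\cong R\Gamma_c(Y,\sB_n(W))[-1].
\]
\item Suppose that a function $W$ on $Y\times S$ is trivial over $S$ at $(\xi,s_0)$. Then $\sB_n(W)$ is ULA over $S$ near this point. If $\sigma\colon\Aff^1\to S$ has $\sigma(0)=s_0$, and $W^\sigma(y,z)=W(y,\sigma(z))$, then the base change map $\sB_n(W)|_{Y\times\{s_0\}}\to\sB_n(W^\sigma)$ is an isomorphism at $\xi$.
\end{enumerate}
\end{lemma}

The next lemma is a form of Kn\"orrer periodicity.

\begin{lemma}\label{lem: knorrer}
Let $W=W'+\sum_{l=1}^r\lambda_l\mu_l$ on $Y=Y'\times\Aff^{2r}$, where $W'$ is a function on the smooth variety $Y'$ and $\lambda_l,\mu_l$ are the coordinates on $\Aff^{2r}$. Let $\iota$ be the inclusion of $\{\lambda=0\}$. Then the Gysin map $\iota_*\sB(W\circ\iota)[-2r](-r)\to\sB(W)$ is an isomorphism along $\{\lambda=\mu=0\}$.
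\end{lemma}

\subsection*{The exponential sums}
From now on we assume \eqref{eqn: hyp}, which implies
\begin{equation}\label{eqn: pbig}
(p-1)(h+1)\ge N+1 .
\end{equation}
The letter $C$ denotes constants that depend only on $k$ and $\theta$.

Let $\cP_h$ be the affine space of polynomials of degree less than $h$, and let $M_N=x^N+\cP_N$. A \emph{degree vector} is a tuple $d=(d_1,\dots,d_k;e_1,\dots,e_k)$ of nonnegative integers with $\sum d_j=\sum e_j$. We write $m$ for this common sum and $\gamma^d$ for $\prod\alpha_j^{d_j}\beta_j^{e_j}$. We identify the swaps with the degree vectors whose entries are $0$ or $1$. Let $X_d\cong\Aff^{2m}$ be the space of tuples of monic polynomials $f_j,g_j$ of degrees $d_j,e_j$. Put
\[
F=\prod_jf_j,\qquad G=\prod_jg_j,\qquad Q=F/G .
\]
We regard $Q$ as a power series in $u$ with constant term $1$. With $\res$ denoting the coefficient of $u$, define
\begin{equation}\label{eqn: W}
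W:=\res(\omega\Log Q),\qquad\text{where}\quad\Log Q:=-\sum_{i=1}^{p-1}\frac{(1-Q)^i}i .
\end{equation}
For $c\in\Gm$, the substitutions $f_j\mapsto c^{d_j}f_j(x/c)$, $g_j\mapsto c^{e_j}g_j(x/c)$, $\omega\mapsto c^N\omega(x/c)$ multiply $W$ by $c^{N+1}$. We call this action \emph{dilation}. It has positive weights on $M_N\times X_d$.

Let $\chi_0\in\mathcal F_N$ and put $\psi(c)=\chi_0(1+cu^{N+1})$. The nontrivial characters $\psi$ correspond in this way to the $q-1$ long intervals $\chi_0\cX_N$. By \eqref{eqn: pbig}, $\Log$ is a group isomorphism from $1+u^{h+1}\F_q[[u]]$ to $u^{h+1}\F_q[[u]]$ modulo $u^{N+2}$. Hence there is an $\omega_0\in M_N(\F_q)$ such that $\chi_0(Q)=\psi(\res(\omega_0\Log Q))$ whenever $Q\equiv1\bmod u^{h+1}$. This congruence is detected both by the average over $\cX_h$ and by the average of $\psi(\res(\phi\Log Q))$ over $\phi\in\cP_h(\F_q)$. The coefficient of $\gamma^d$ in $\cM(\chi_0\cX_h)$ is therefore
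\begin{equation}\label{eqn: coefficient}
q^{-m-h}\sum_{\omega\in\omega_0+\cP_h(\F_q)}\ \sum_{X_d(\F_q)}\psi(W).
\end{equation}
Only degree vectors with all entries at most $N$ occur. For these,
\begin{equation}\label{eqn: betti}
\begin{split}
\dim H^*_c\big((\omega_0+\cP_h)\times X_d,\sL_\psi(W)\big)&\le C^{N+1},\\
\dim H^*_c\big(M_N\times X_d\times\Gm,\sE(W)\big)&\le C^{N+1}.
\end{split}
\end{equation}
Indeed, integrating over $\omega$ restricts us to $Q\equiv1\bmod u^{h+1}$, where $h=N$ in the second case. Take the coefficients of $u^{h+1},\dots,u^{N+1}$ in $Q$ as new variables, subject to $Qu^mG\equiv u^mF\bmod u^{N+2}$, and use $1/z$ in place of $z$. There are then $O_k(N+1)$ variables and equations, and the equations and the phase have degree at most $k+1+1/\theta$. By \cite[Theorem 12]{katzbetti}, the total Betti number of such a character sum of bounded degree is at most exponential in the number of variables and equations.

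\subsection*{Critical points}
The \emph{multiple part} of a polynomial is what remains after its simple zeros are removed.

\begin{lemma}\label{lem: critical}
A point of $(x^N+\cP_h)\times X_d$ is critical for $W$ if and only if $Q\equiv1\bmod u^{h+1}$ and all the $f_j$ and $g_j$ divide $\omega$. In particular, the critical locus is finite over $x^N+\cP_h$.
\end{lemma}

\begin{lemma}\label{lem: exceptional}
There is a closed subset $\Sigma_{N,h}$ of $x^N+\cP_h$, defined over $\F_q$ and of dimension at most $h-\lfloor h/(6k)\rfloor$, with the following property. If $\omega\notin\Sigma_{N,h}$, then the multiple part of $\omega$ has degree at most $h/k$, and for all $d$ every critical point above $\omega$ has $F=G$.
\end{lemma}

\begin{lemma}\label{lem: trivial}
Let $v$ and $\omega_0$ be polynomials whose coefficients are functions on a smooth variety $S$. For $\phi\in\cP_h$ write $\omega=\omega_0+\phi$, and consider the function $\res(v\omega\Log Q)$ on $\cP_h\times X_d\times S$. Let $\xi$ be a point at which $\omega$ is nonzero and prime to $v$, the multiple part of $\omega$ has degree at most $h/k$, and
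\begin{equation}\label{eqn: diagonal}
F=G,\qquad f_j\mid\omega\ \text{ and }\ g_j\mid\omega\ \text{ for all }j .
\end{equation}
Then the function is trivial over $S$ at $\xi$, and all its critical points near $\xi$ satisfy \eqref{eqn: diagonal}.
\end{lemma}

\section{Proof of Theorem~\ref{thm: independence}}\label{sec: independence}

Fix $\psi$ and a degree vector $d$ with entries at most $N$. Take $\eta$ trivial, and put $s=\lfloor h/(6k)\rfloor$. Let $J(\omega_0)$ be the double sum in \eqref{eqn: coefficient}. We show that it is almost independent of $\omega_0$.

Let $Y=\cP_h\times X_d$, and regard $W=\res((\omega_0+\phi)\Log Q)$ as a function on $Y\times M_N$. Given $\omega_0\in M_N(\F_q)$, define a path in $M_N$ by $\sigma(z)=z^N\omega_0(x/z)$. Then $\sigma(0)=x^N$ and $\sigma(1)=\omega_0$. Let $\Gm$ act on $Y$ by dilation and on $z$ with weight $1$. This action fixes $W^\sigma/z^{N+1}$, so it identifies $\sE_{N+1}(W^\sigma)$ with the external product of its restriction to $z=1$ and the constant sheaf on $\Gm$. By the trace formula, $(q-1)J(\omega_0)$ is the alternating trace of Frobenius on the groups
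\begin{equation}\label{eqn: groups}
H^a_c(Y\times\Gm,\sE_{N+1}(W^\sigma))\cong H^{a-1}_c(Y,\sB_{N+1}(W^\sigma)).
\end{equation}
The isomorphism here is Lemma~\ref{lem: boundary}(b).

Let $Y^\circ$ be the complement in $Y$ of the set of critical points of $W|_{Y\times\{x^N\}}$ that lie above $\Sigma_{N,h}$. The function $W$ is trivial over $M_N$ at every point of $Y^\circ\times\{x^N\}$. This is automatic at noncritical points. At critical points it follows from Lemmas~\ref{lem: critical}, \ref{lem: exceptional}, and~\ref{lem: trivial}, with $v=1$. Lemma~\ref{lem: boundary}(c) now gives an isomorphism
\[
\sB_{N+1}(W^\sigma)|_{Y^\circ}\cong\sB_{N+1}(W)|_{Y^\circ\times\{x^N\}}
\]
over $\F_q$. The right-hand side does not depend on $\omega_0$.

The set $Y\smallsetminus Y^\circ$ has dimension at most $h-s$. By Lemma~\ref{lem: boundary}(a) and \eqref{eqn: semiperverse}, its compactly supported cohomology with coefficients in $\sB_{N+1}(W^\sigma)$ vanishes above degree $(2m+h+1)+(h-s)$. Hence, for $a\ge2m+2h+4-s$, the Frobenius module \eqref{eqn: groups} does not depend on $\omega_0$. In the other degrees the weights are at most $2m+2h+3-s$, and the total dimension is at most $C^N$ by \eqref{eqn: betti}. Therefore
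\[
q^{-m-h}\,|J(\omega_0)-J(x^N)|\le C^Nq^{(3-s)/2}\le C^Nq^{2-h/(12k)} .
\]

All intervals $\chi_1\cX_h$ contained in $\chi_0\cX_N$ have the same $\psi$, and $\cM(\chi_0\cX_N)$ is the average of their moments. There are at most $(N+1)^{2k}$ degree vectors to consider, so Theorem~\ref{thm: independence} follows.

\section{Proof of the recurrence}\label{sec: recurrence}

In this section $\theta=1$ and $h=N$. We fix $\psi$ and $\eta$. For a complex $K$ of Frobenius modules that is graded by degree vectors, let $[K]$ be the polynomial whose coefficient of $\gamma^d$ is the alternating trace of Frobenius on $K_d$.

With $W$ as in \eqref{eqn: W} and $\pr\colon M_N\times X_d\to M_N$ the projection, define
\[
\Phi_{N,d}:=\pr_!\sB(W)[2m+N+1](m+1),\qquad\Phi_N:=\bigoplus_d\Phi_{N,d},
\]
and put $K_N:=R\Gamma_c(M_N,\Phi_N)[N](N)$. By Lemmas~\ref{lem: boundary}(a) and~\ref{lem: critical}, $\Phi_{N,d}$ is semiperverse, and it vanishes if an entry of $d$ exceeds $N$. Lemma~\ref{lem: boundary}(b), applied to dilation with $z$ of weight $N+1$, gives
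\[
K_{N,d}\cong R\Gamma_c(M_N\times X_d\times\Gm,\sE(W))[2m+2N+2](m+N+1).
\]
Thus $H^a(K_N)$ vanishes for $a>0$ and has weights at most $a$, and $\dim H^*(K_N)\le C^{N+1}$. By \eqref{eqn: coefficient},
\begin{equation}\label{eqn: Ktrace}
[K_N]=\frac1q\sum_{z\in\F_q^\times}\eta(z)\,\cM(\mathcal I_z),
\end{equation}
where $\mathcal I_z$ is the long interval that corresponds to the character $c\mapsto\psi(c/z)$.

We first describe the contribution of $i$ simple zeros of $\omega$ at infinity. Let $\cV$ be the graded vector space whose basis is the set of swaps. Let $\sN_i$ be the sheaf on $\Gm^i$ that is obtained by extending $\sL_\eta(\prod_\nu(-1/\epsilon_\nu))$ by zero from the open set where the coordinates $\epsilon_\nu$ are distinct. With $\jmath\colon\Gm^i\to\Aff^i$ the inclusion, put
\[
E_i:=\big(\cV^{\otimes i}\otimes(\jmath_*\sN_i)_0\big)^{S_i}[2i](i).
\]

\begin{lemma}\label{lem: E}
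The cohomology of $E_i$ lies in degrees from $-2i$ to $-i$, has weights at most $D-i$, and has dimension at most $C^i$. Moreover,
\[
\sum_{i\ge0}[E_i]t^i=\Delta^\eta(t)\sum_{i\ge0}\Lambda_it^i,\qquad\Lambda_0=1,\quad\|\Lambda_i\|\le C^iq^{-i/2},
\]
where $\Delta^\eta=\Delta$ if $\eta$ is trivial and $\Delta^\eta=1$ otherwise.
\end{lemma}

\begin{proof}
We use Getzler's $S_i$-equivariant resolution of an extension by zero from a configuration space (see \cite{getzler} and \cite[Example 3.14]{petersen}). It has one summand for each partition of $\{1,\dots,i\}$ into blocks. This summand is the restriction of the Kummer sheaf to the corresponding diagonal, tensored with $\Pi_b[1-b]$ for each block of size $b$. Here $\Pi_b$ is the top homology of the partition lattice. It is trivial for $b=1$, and its restriction to $S_{b-1}$ is the regular representation~\cite{stanley}.

Apply $\jmath_*$ and take the stalk at $0$. By the K\"unneth formula, the Kummer sheaf contributes $\Ql\oplus\Ql(-1)[-1]$ for a block of size $b$ if $\eta^b$ is trivial, and $0$ otherwise. Hence $\bigoplus_iH^*(E_i)$ is the limit of a spectral sequence whose first page is the graded symmetric algebra on the sum of the spaces
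\[
(\cV^{\otimes b}\otimes\Pi_b)^{S_b}\otimes\big(\Ql(b)[b+1]\oplus\Ql(b-1)[b]\big),\qquad\eta^b=1 .
\]
The space indexed by $b$ contributes $b$ to $i$. It has dimension at most $2D^b$ and lies in degrees $-b-1$ and $-b$. This gives the assertions on degree and dimension.

The weights of this space are at most $-b$, with one exception. When $b=1$ and $\eta$ is trivial, there is a summand $\cV[1]$ of weight $0$. It lies in odd degree, so it generates an exterior algebra on $D$ generators, whose generating function is $\Delta(t)$. The other assertions follow, with $\sum\Lambda_it^i$ the generating function of the algebra on the remaining generators.
\end{proof}

Next we construct a cohomology theory in which only simple zeros can go to infinity. Let $Y=(\PP^1)^N$, with coordinates $\rho_\nu$, and let $\jmath\colon\Aff^N\to Y$ be the inclusion. For $I\subseteq\{1,\dots,N\}$, let $Y_I$ be the set where $\rho_\nu=\infty$ exactly for $\nu\in I$. For a complex $\sG$ on $\Aff^N$, let $\sG^I$ be its extension by zero from the open set where the $\rho_\nu$ with $\nu\in I$ are distinct.

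\begin{lemma}\label{lem: flat}
There is an exact functor $\jmath_\flat$ from complexes on $\Aff^N$ to complexes on $Y$, compatible with $S_N$ and Frobenius, such that
\begin{equation}\label{eqn: flat}
(\jmath_\flat\sG)|_{Y_I}\cong(\jmath_*\sG^I)|_{Y_I}
\end{equation}
naturally for every $I$. If $\sG$ is semiperverse, then so is $\jmath_\flat\sG$, and $H^a(Y,\jmath_\flat\sG)=0$ for $a>N/2$.
\end{lemma}

\begin{proof}
For a graph $\Gamma$ on $\{1,\dots,N\}$, let $\Aff_\Gamma\subseteq\Aff^N$ be the closed set where $\rho_\nu=\rho_{\nu'}$ for every edge $\nu\nu'$. Let $Z_\Gamma\subseteq Y$ be the closed set where $\rho_\nu=\infty$ for every endpoint $\nu$ of an edge. Regard the complexes $(\jmath_*(\sG|_{\Aff_\Gamma}))|_{Z_\Gamma}$ as complexes on $Y$. With their restriction maps they form a cube indexed by the graphs. We define $\jmath_\flat\sG$ to be its total fiber, taken in the stable $\infty$-category of constructible complexes. The empty graph gives a map $\jmath_\flat\sG\to\jmath_*\sG$.

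On $Y_I$, only the graphs whose edges lie within $I$ contribute. The total fiber of the complexes $\sG|_{\Aff_\Gamma}$ over these graphs is $\sG^I$, as one sees on stalks. This proves \eqref{eqn: flat}. Since $\jmath$ is affine, it also shows that $\jmath_\flat$ preserves semiperversity.

To prove the vanishing, stratify $\Aff^N$ by the pattern of equalities among the coordinates. By exactness, we may assume that $\sG$ is extended by zero from one stratum. Suppose that this stratum has $n$ blocks of size one and $r$ larger blocks, so that $r\le N/2$. Its closure in $Y$ is $(\PP^1)^r\times(\PP^1)^n$. By \eqref{eqn: flat}, $\jmath_\flat\sG$ vanishes where one of the first $r$ coordinates is infinite, and maps isomorphically to $\jmath_*\sG$ on $\Aff^r\times(\PP^1)^n$. Therefore
\[
R\Gamma(Y,\jmath_\flat\sG)\cong R\Gamma_c(\Aff^r,\pr_*\sG),
\]
where $\pr\colon\Aff^r\times\Aff^n\to\Aff^r$. This map is affine, so $\pr_*\sG$ is semiperverse, and \eqref{eqn: semiperverse} finishes the proof.
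\end{proof}

Let $\sG$ be the pullback of $\Phi_N$ under the finite map $\rho\mapsto\prod(x-\rho_\nu)$. Put $s=\lfloor N/(12k)\rfloor$, and assume for now that $s\ge1$. The quotient $Y/S_N$ is the disjoint union of the spaces $M_{N-i}$, where $i$ is the number of zeros at infinity. Let $\Sigma\subseteq Y/S_N$ be the closure of the union of the $M_{N-i}$ with $i\ge s$ and the $\Sigma_{N-i,N-i}$ with $i<s$. By Lemma~\ref{lem: exceptional},
\begin{equation}\label{eqn: dimSigma}
\dim\Sigma\le N-s .
\end{equation}
Let $Y^\circ\subseteq Y$ be the inverse image of the complement of $\Sigma$. Put $M^\circ_{N-i}=M_{N-i}\smallsetminus\Sigma$, and define $K^\circ_{N-i}$ in the same way as $K_{N-i}$, with $M^\circ_{N-i}$ in place of $M_{N-i}$.

\begin{lemma}\label{lem: factor}
If $|I|=i<s$, then there is an isomorphism of graded Frobenius modules
\[
H^*_c(Y^\circ\cap Y_I,\jmath_\flat\sG)^{S_i\times S_{N-i}}[N](N)\cong H^*(K^\circ_{N-i}\otimes E_i).
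\]
\end{lemma}

\begin{proof}
Put $\epsilon_\nu=1/\rho_\nu$ for $\nu\in I$, and write
\[
\omega=c\,v\,\omega_1,\qquad c=\prod_{\nu\in I}\frac{-1}{\epsilon_\nu},\quad v=\prod_{\nu\in I}(1-\epsilon_\nu x),\quad\omega_1=\prod_{\nu\notin I}(x-\rho_\nu).
\]
Taking invariants under $S_{N-i}$ commutes with $\jmath_*$, so we may work on $M_{N-i}\times\Aff^i$ with coordinates $(\omega_1,\epsilon)$. Let $\cU$ be the open neighborhood of $M^\circ_{N-i}\times\{0\}$ on which $\omega_1\in M^\circ_{N-i}$, the polynomials $v$ and $\omega_1$ are coprime, and the image in $Y/S_N$ avoids $\Sigma$. Let $\cU^\times\subseteq\cU$ be the set where the $\epsilon_\nu$ are nonzero and distinct. The map $\omega\colon\cU^\times\to M_N$ is \'etale.

For a degree vector $d'$, we mark the objects attached to $X_{d'}$ with a prime. Consider $W'=\res(v\omega_1\Log Q')$ on $\cU\times X_{d'}$. Let $\mathcal C_{d'}$ be the closed set where $F'=G'$ and all the $f_j',g_j'$ divide $\omega_1$. It is finite over $\cU$. Define a complex on $\cU$ by
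\[
\Phi'_{d'}:=\pr_*\big(\sB(W')|_{\mathcal C_{d'}}\big)[2m'+N-i+1](m'+1).
\]
Apply Lemma~\ref{lem: trivial} with $h=N-i$ and $S=\Aff^i$. Together with Lemma~\ref{lem: boundary}, it shows that near each point of $\mathcal C_{d'}$ the complex $\sB(W')$ is supported on $\mathcal C_{d'}$, is ULA over $\Aff^i$, and commutes with restriction to $\epsilon=0$. Hence $\Phi'_{d'}$ is ULA over $\Aff^i$. By Lemma~\ref{lem: exceptional}, its restriction to $M^\circ_{N-i}\times\{0\}$ is $\Phi_{N-i,d'}$.

We claim that there is an $S_i$-equivariant isomorphism
\begin{equation}\label{eqn: factorization}
\Phi_{N,d}|_{\cU^\times}\cong\bigoplus_{(w_\nu)_{\nu\in I}}\Phi'_{d-\sum w_\nu}[i]\otimes\sL_\eta(c),
\end{equation}
where the $w_\nu$ are swaps and terms with a negative degree are omitted.

A critical point of $W$ above $\cU^\times$ satisfies \eqref{eqn: diagonal}, and each $\rho_\nu$ with $\nu\in I$ is a simple zero of $\omega$. So
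\[
w_\nu=\big(\{j:f_j(\rho_\nu)=0\},\ \{j:g_j(\rho_\nu)=0\}\big)
\]
is a swap, and it is locally constant on the critical locus. Fix these swaps, and put $d'=d-\sum w_\nu$ and $r=m-m'$. Removing the factors $x-\rho_\nu$ identifies this part of the critical locus with $\mathcal C_{d'}|_{\cU^\times}$.

Now let the removed zeros vary. Write $y_1,\dots,y_r$ for those of the $f_j$ and $y_1',\dots,y_r'$ for those of the $g_j$. We pair the zeros that belong to the same $\nu$ in increasing order of $j$. Multiplication gives a map $\cU^\times\times X_{d'}\times\Aff^{2r}\to\cU^\times\times X_d$, which is \'etale at our critical points. Put
\begin{equation}\label{eqn: telescope}
\lambda_l=y_l'-y_l,\qquad Q_l=\prod_{n\le l}\frac{x-y_n}{x-y_n'},\qquad\text{so that}\quad Q_r-1=\sum_{l=1}^r\frac{\lambda_lQ_{l-1}}{x-y_l'} .
\end{equation}
We have $Q=Q'Q_r$. Also $\Log Q-\Log Q'=(Q-Q')E(Q,Q')$ for a polynomial $E$ with $E(1,1)=1$. Hence
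\[
W=cW'+\sum_{l=1}^r\lambda_l\mu_l,\qquad\mu_l=\res\frac{\omega\,E(Q,Q')\,Q'Q_{l-1}}{x-y_l'} .
\]
Where $Q'=1$ and $\lambda=0$, we have $\mu_l=\omega(y_l)$. Since the $\rho_\nu$ are simple zeros of $\omega$, the $\lambda_l$ and $\mu_l$ vanish at our critical points and form \'etale coordinates there, relative to $\cU^\times\times X_{d'}$.

By Lemma~\ref{lem: knorrer}, the Gysin map of $\{\lambda=0\}$ identifies $\sB(W)$ on this part of the critical locus with $\sB(cW')[-2r](-r)$. Rescaling $z$ by $c$ shows that $\sB(cW')\cong\sB(W')\otimes\sL_\eta(c)$. These maps are defined over $\F_q$ and do not depend on an ordering of $I$. This proves \eqref{eqn: factorization}.

By \eqref{eqn: flat}, \eqref{eqn: factorization}, and \eqref{eqn: ula}, the complex on $M^\circ_{N-i}$ obtained from $\jmath_\flat\sG$ is $\Phi_{N-i}[i]\otimes\cV^{\otimes i}\otimes(\jmath_*\sN_i)_0$. Taking cohomology and $S_i$-invariants gives the lemma.
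\end{proof}

We now prove Theorem~\ref{thm: recurrence}. Let
\[
\mathcal K:=R\Gamma_c(Y^\circ,\jmath_\flat\sG)^{S_N}[N](N).
\]
Lemma~\ref{lem: flat}, \eqref{eqn: dimSigma}, and \eqref{eqn: semiperverse} show that
\begin{equation}\label{eqn: vanishing}
H^a(\mathcal K)=0\qquad\text{for }a\ge2-s .
\end{equation}
Filter $Y^\circ$ by the number of coordinates at infinity. By Lemma~\ref{lem: factor}, this gives a spectral sequence that converges to $H^*(\mathcal K)$ and has first page $\bigoplus_{i<s}H^*(K^\circ_{N-i}\otimes E_i)$.

By \eqref{eqn: dimSigma} and \eqref{eqn: semiperverse}, the cone of $K^\circ_{N-i}\to K_{N-i}$ lies in degrees at most $i-s$. The complex $E_i$ lies in degrees at most $-i$. So in total degree $a\ge2-s$, the first page equals
\[
\mathcal H_a:=\bigoplus_{i<s}H^a(K_{N-i}\otimes E_i).
\]
A nonzero summand $H^{a'}(K_{N-i})\otimes H^{a''}(E_i)$ has $a'\le0$ and $a''\ge-2i$, and its weights are at most $a'+D-i$. Hence $\mathcal H_a$ has weights at most $D+a/2$ for every $a$.

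Call an eigenvalue \emph{large} if its weight exceeds $D+1-s/2$. Large eigenvalues can occur in $\mathcal H_a$ only for $a>2-s$. In particular, the spectral sequence has none in total degree $2-s$. Its large part in degrees above $2-s$ therefore receives no differentials from lower degrees, and converges to zero by \eqref{eqn: vanishing}. It follows that the large eigenvalues cancel in $\sum_{i<s}[K_{N-i}][E_i]$. For $i\ge s$, the complex $K_{N-i}\otimes E_i$ has no large eigenvalues at all. Counting the remaining eigenvalues, we obtain
\begin{equation}\label{eqn: relation}
\Big\|\sum_{i=0}^N[K_{N-i}][E_i]\Big\|\le C^{N+1}q^{(D+1)/2-s/4}\le C^{N+1}q^{D+1-N/(48k)} .
\end{equation}
This also holds when $s=0$, since there are then no large eigenvalues.

The coefficient of $t^i$ in $(\sum\Lambda_it^i)^{-1}$ has norm at most $C^iq^{-i/2}$. So Lemma~\ref{lem: E} and \eqref{eqn: relation} show that the coefficient of $t^N$ in $\Delta^\eta(t)\sum_N[K_N]t^N$ has norm at most $C^{N+1}q^{D+1-N/(48k)}$.

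If $\eta$ is trivial, then $[K_N]=(1-1/q)\cM_N$ by \eqref{eqn: Ktrace}, and we get the first bound of the theorem. If $\eta$ is nontrivial, we get a bound for $[K_N]$ itself. The sum of \eqref{eqn: Ktrace} over the nontrivial $\eta$ is $(1-1/q)(\cM(\mathcal I_1)-\cM_N)$. As $\psi$ is arbitrary, this gives the second bound.

\section{Proofs of the lemmas on critical points}\label{sec: critical}

We will use the fact that, for monic $f$, the pairing $(a,b)\mapsto\res(ab/f)$ on polynomials modulo $f$ is perfect.

\begin{proof}[Proof of Lemma~\ref{lem: critical}]
The derivatives of $W$ along $\cP_h$ vanish exactly when $\Log Q\equiv0\bmod u^{h+1}$, that is, when $Q\equiv1\bmod u^{h+1}$. Assume this. If $f_j$ varies by $\dot f$, where $\deg\dot f<d_j$, then $W$ varies by
\[
\res\big(\omega\,(1-(1-Q)^{p-1})\,\dot f/f_j\big).
\]
By \eqref{eqn: pbig} this equals $\res(\omega\dot f/f_j)$, which vanishes for all $\dot f$ exactly when $f_j\mid\omega$. The same argument applies to $g_j$.
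\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem: exceptional}]
Put $s=\lfloor h/(6k)\rfloor$. We may assume that $s\ge1$. The \emph{excess} of a polynomial is its degree minus its number of distinct zeros. Let $\Sigma_{N,h}$ be the closure of the set of $\omega$ that have excess at least $s$ or lie below a critical point with $F\ne G$. Outside this set, the multiple part of $\omega$ has degree less than $2s\le h/k$. It remains to bound the dimension.

Let $1\le e\le h/2$. A polynomial of excess at least $e$ has a monic divisor of degree $r+e$ with exactly $r$ distinct zeros, for some $r\le e$. Such divisors form finitely many families of dimension $r$. Since $r+e\le h$, divisibility by one of them imposes $r+e$ independent conditions on $x^N+\cP_h$. Hence
\begin{equation}\label{eqn: excess}
\dim\{\omega\in x^N+\cP_h:\ \omega\text{ has excess at least }e\}\le h-e .
\end{equation}
With $e=s$, this deals with the first kind of $\omega$.

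For the second kind, let $R\subseteq\Aff^N$ be the scheme defined by
\[
\prod_{\nu=1}^N(1-\rho_\nu u)\equiv1\bmod u^{N-h+1}.
\]
It parametrizes the ordered zeros of the polynomials in $x^N+\cP_h$, and it is finite over that space. The logarithmic derivative of the product with respect to $\rho_\nu$ is $-u/(1-\rho_\nu u)$. By Vandermonde's determinant, $R$ is smooth of dimension $h$ at every point that has at least $N-h$ distinct coordinates.

At a critical point, each $f_j$ and $g_j$ is a product of some of the factors $x-\rho_\nu$ of $\omega$. So there are integers $n_\nu$ with $|n_\nu|\le k$ and $\sum n_\nu=0$ such that
\begin{equation}\label{eqn: relationroots}
Q=\prod_{\nu=1}^N(1-\rho_\nu u)^{n_\nu}\equiv1\bmod u^{h+1}.
\end{equation}
Suppose that $F\ne G$. Then the numerator and denominator of this product are distinct but congruent modulo $u^{h+1}$, so the positive $n_\nu$ have sum greater than $h$. Thus more than $h/k$ of the $n_\nu$ are positive, and likewise more than $h/k$ are negative. Fix one of the finitely many such vectors $(n_\nu)$, and let $R'\subseteq R$ be the subscheme defined by the congruence in \eqref{eqn: relationroots}. It suffices to prove that $\dim R'\le h-s$.

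Suppose that $R'$ has a component of dimension greater than $h-s$. Choose $2s$ disjoint pairs of indices $(\nu,\nu')$ with $n_\nu>0>n_{\nu'}$. The component is a cone, so its intersection with the $2s$ hyperplanes $\rho_\nu=\rho_{\nu'}$ is nonempty and has dimension greater than $h-3s$. By \eqref{eqn: excess}, this intersection contains a point $\xi$ of excess less than $3s$. In particular, $R$ is smooth at $\xi$, and the $4s$ chosen coordinates of $\xi$ take more than $s$ distinct values.

Select $s$ of the pairs, with distinct values. The corresponding vectors $\partial/\partial\rho_\nu-\partial/\partial\rho_{\nu'}$ are tangent to $R$ at $\xi$, because $\rho_\nu=\rho_{\nu'}$ there. Along them, the product in \eqref{eqn: relationroots} has logarithmic derivatives
\[
-(n_\nu-n_{\nu'})\,\frac u{1-\rho_\nu u}.
\]
We have $0<n_\nu-n_{\nu'}\le2k<p$, and the $s$ values $\rho_\nu$ are distinct. So these series are linearly independent modulo $u^{h+1}$. The tangent space of $R'$ at $\xi$ therefore has dimension at most $h-s$, which is a contradiction.
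\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem: trivial}]
On an \'etale neighborhood of $\xi$, we can write each $f_j$ as $\hat f_j$ times linear factors $x-y_l$, and each $g_j$ as $\hat g_j$ times linear factors $x-y_l'$. At $\xi$, the linear factors account for the simple zeros of $\omega$, and $\hat f_j,\hat g_j$ divide its multiple part. Put $\hat F=\prod\hat f_j$ and $\hat G=\prod\hat g_j$. Since $F=G$ at $\xi$, we may number the linear factors so that $y_l=y_l'$ at $\xi$ for $1\le l\le r$. Also $\hat F=\hat G$ at $\xi$, and their degree $\hat m$ is at most $h$.

Write $\hat F-\hat G=\sum_{n<\hat m}c_nx^n$. In the notation of \eqref{eqn: telescope},
\[
Q-1=\sum_{l=1}^r\frac{\lambda_lQ_{l-1}}{x-y_l'}+\sum_{n<\hat m}\frac{c_nx^nQ_r}{\hat G}.
\]
We have $\Log Q=(Q-1)E(Q)$ for a polynomial $E$ with $E(1)=1$. Hence
\begin{equation}\label{eqn: normalform}
\res(v\omega\Log Q)=\sum_{l=1}^r\lambda_l\mu_l+\sum_{n<\hat m}c_n\hat\mu_n,
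\end{equation}
where
\[
\mu_l=\res\frac{v\omega E(Q)Q_{l-1}}{x-y_l'},\qquad\hat\mu_n=\res\frac{v\omega E(Q)Q_rx^n}{\hat G}.
\]
So our function factors through the map $\kappa=(\lambda,\mu,\hat\mu,\hat f,\hat g)$ to an affine space.

We check that $(\kappa,\pr_S)$ is smooth at $\xi$. Hold $\lambda$, $\hat f$, $\hat g$, and the point of $S$ fixed. It suffices to show that $(\mu,\hat\mu)$ has surjective differential in the remaining variables $y$ and $\phi$. On this locus $Q$ and all the $Q_l$ equal $1$, so
\[
\mu_l=(v\omega)(y_l),\qquad\hat\mu_n=\res(v\omega x^n/\hat G).
\]
The matrix $\partial\mu/\partial y$ is diagonal and invertible, since the $y_l$ are simple zeros of $v\omega$ at $\xi$. The functions $\hat\mu_n$ do not depend on $y$. Finally, $\partial\hat\mu/\partial\phi$ is surjective, since $v$ is prime to $\hat G$ and $\hat m\le h$. This proves triviality over $S$.

At a critical point near $\xi$, the derivatives of \eqref{eqn: normalform} with respect to $\mu_l$ and $\hat\mu_n$ vanish. Thus all $\lambda_l$ and $c_n$ vanish, and $F=G$. Varying $f_j$ and $g_j$ as in the proof of Lemma~\ref{lem: critical} then shows that they divide $v\omega$. They are prime to $v$ near $\xi$, so they divide $\omega$.
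\end{proof}

\section{Using the recurrence to evaluate moments in short intervals}\label{sec: recipe}

We now prove Theorem~\ref{thm: main}. Implied constants may depend on $k$, $\theta$, and $q$. Put $t_0=q^{1/(50k)}$ and
\[
\Psi(t;A,B):=\sum_{N\ge0}\cM_N(A,B)t^N,\qquad H(t):=\Delta(t)\Psi(t;A,B).
\]
The coefficient of $t^N$ in $H$ has degree at most $N$ in each $\alpha_j$ and $\beta_j$. By Theorem~\ref{thm: recurrence}, its norm is $O(q^{-N/(49k)})$ if $q$ is large in terms of $k$. Taking $q$ larger if necessary, we may assume that $t_0\ge2\cdot4^k$ and that $H$ is holomorphic on a neighborhood of the set where $|t|\le t_0$ and all $|\alpha_j|,|\beta_j|\le2$.

Suppose that $1/2<|\alpha_j|,|\beta_j|<2$ and that the $D$ numbers $\gamma^w$ are distinct. The residue theorem gives
\begin{equation}\label{eqn: residues}
\cM_N(A,B)=\sum_w(\gamma^w)^NC_w(A,B)+\frac1{2\pi i}\int_{|t|=t_0}\frac{H(t)\,dt}{\Delta(t)\,t^{N+1}},
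\end{equation}
where $C_w(A,B)$ is the value of $(1-\gamma^wt)\Psi(t;A,B)$ at $t=1/\gamma^w$. We have $|\Delta(t)|\ge1$ on the contour. So the integral is holomorphic and $O(t_0^{-N})$ throughout the region $1/2<|\alpha_j|,|\beta_j|<2$.

We first identify the coefficient for the empty swap,
\[
C_0(A,B)=H(1)\prod_{w\ne0}(1-\gamma^w)^{-1}.
\]
This is meromorphic for $|\alpha_j|,|\beta_j|<2$. If all $|\alpha_j|,|\beta_j|\le1/2$, then $(1-t)\Psi$ is holomorphic for $|t|\le2$, so $\cM_N\to C_0$ uniformly. Since $\mathcal F_N$ is a union of cosets of $\cX_N$, the average of $\chi(F/G)$ over $\mathcal F_N$ vanishes unless $Q\equiv1\bmod u^{N+1}$. When $N\ge m$, this congruence forces $F=G$. So the coefficient of $\gamma^d$ in $\cM_N$ equals the one in $\mathcal Z$ for all $N\ge m$. It follows that $C_0=\mathcal Z$.

The functional equation determines the other coefficients. For $\Theta\in U(N)$,
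\[
\det(I-\alpha\Theta)\det(I-\beta\Theta^*)=(\alpha\beta)^N\det(I-\beta^{-1}\Theta)\det(I-\alpha^{-1}\Theta^*).
\]
Taking $\Theta=e^{2\pi it}\Theta_\chi$ in the definition of the moment, we find that $\cM_N(A,B)=(\gamma^w)^N\cM_N(A_w,B_w)$. Hence $\Psi(t;A,B)=\Psi(\gamma^wt;A_w,B_w)$, and so
\[
C_w(A,B)=C_0(A_w,B_w)=\mathcal Z(A_w,B_w).
\]
The sum in \eqref{eqn: residues} is therefore $\mathcal R_N(A,B)$. Thus $\mathcal R_N$ is holomorphic for $1/2<|\alpha_j|,|\beta_j|<2$, and in this region
\[
\cM_N(A,B)=\mathcal R_N(A,B)+O\big(q^{-N/(50k)}\big).
\]

Finally, suppose that all $\alpha_j,\beta_j$ have modulus $1$. Theorems~\ref{thm: independence} and~\ref{thm: recurrence} give
\[
|\cM(\chi_0\cX_h;A,B)-\cM_N(A,B)|\le C^Nq^{2-h/(12k)}+C^{N+1}q^{C-N/(48k)} .
\]
Since $h\le N\le h/\theta$, this is $O(q^{-h/(50k)})$ once $q$ is large in terms of $k$ and $\theta$. Theorem~\ref{thm: main} follows.

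To deduce Corollary~\ref{cor: ks}, put $\alpha_j=e^{\varepsilon a_j'}$ and $\beta_j=e^{\varepsilon b_j'}$ for generic $a_j',b_j'$, and take the constant term of $\mathcal R_N$ at $\varepsilon=0$. Each $Z(A_w,B_w)$ has a pole of order $k^2$, and $(\gamma^w)^N$ is the exponential of a multiple of $N\varepsilon$. So the constant term is a polynomial in $N$ of degree at most $k^2$. Its coefficient of $N^{k^2}$ is $a_k$ times the corresponding coefficient for \eqref{eqn: cue}, and the latter is $\prod_{j=0}^{k-1}j!/(j+k)!$ by \cite{ks}.

\appendix

\section{Proofs of Lemmas~\ref{lem: boundary} and~\ref{lem: knorrer}}\label{sec: appendix}

By a theorem of Katz and Laumon~\cite[1.3.1.2]{laumon}, the extension by zero of $\sL_\psi(\mu/z)$ to the $(\mu,z)$-plane is ULA over the $z$-line. By base change and \eqref{eqn: ula}, this has the following consequence.
\begin{enumerate}
\item[$(*)$] Let $b$ be a function on a variety $S$, and let $\sN$ be a complex on an open set $S^\circ$ on which $b$ is invertible. Then the direct image of $\sL_\psi(\mu/b)\otimes\sN$ from $\Aff^1\times S^\circ$ to $\Aff^1\times S$ vanishes along $b=0$.
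\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem: boundary}]
(a) The complex $\sE_n(W)[\dim Y+1]$ is semiperverse and $\jmath$ is affine. This gives the first assertion. Near a noncritical point, the map $(W,z)$ to $\Aff^2$ is smooth. So $\sB_n(W)$ vanishes there, by smooth base change and $(*)$ with $b=z^n$.

(b) After multiplying all the weights by $q-1$, we may assume that $\jmath_*\sE_n(W)$ is equivariant. For a linear action of $\Gm$ with positive weights, the cohomology of an equivariant complex is its stalk at the origin~\cite{springer}. Dually, the compactly supported cohomology is the costalk at the origin. The costalks of $\jmath_*\sE_n(W)$ vanish along $z=0$, so $R\Gamma_c(Y\times\Aff^1,\jmath_*\sE_n(W))=0$. The assertion follows by excision.

(c) Locally, $\jmath_*\sE_n(W)$ is the pullback of $\jmath_*\sE_n(W_0)$ under a smooth map to $Y_0\times S\times\Aff^1$. A complex on $Y_0\times S$ that is pulled back from $Y_0$ is ULA over $S$ \cite[Th.\ finitude, 2.16]{sga}, and this gives the first assertion. The map $(y,z)\mapsto(\kappa(y,\sigma(z)),z)$ to $Y_0\times\Aff^1$ is a base change of $(\kappa,\pr_S)$, so it is also smooth. Smooth base change therefore identifies both sides of the map in (c), compatibly, with the pullback of $\sB_n(W_0)$.
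\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem: knorrer}]
Gysin maps compose, so we may assume that $r=1$. The cone of the Gysin map is the restriction to $z=0$ of the direct image of $\sE(W)$ from the open set $\{\lambda z\ne0\}$. We must show that this direct image vanishes at each point $(y',\lambda,\mu,z)=(y',0,0,0)$.

Blow up the locus $\lambda=z=0$. By proper base change, the stalk in question is the cohomology of the exceptional line, with coefficients in the direct image to the blowup. This line has coordinate $t=\lambda/z$, and
\[
\sE(W)=\sL_\psi(\mu t)\otimes\sE(W').
\]
The direct image vanishes at $t=\infty$, by $(*)$ with $b=1/t$. For finite $t$, the sheaf $\sL_\psi(\mu t)$ is lisse, and it is constant along $\mu=0$. By the K\"unneth formula, the stalk is
\[
\sB(W')_{y'}\otimes R\Gamma_c(\Aff^1,\jmath_*\Ql),
\]
where $\jmath\colon\Gm\to\Aff^1$. The second factor vanishes, because up to shift and twist it is dual to $R\Gamma(\Aff^1,\jmath_!\Ql)=0$.
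\end{proof}

\end{document}
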